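\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\mc}{\mathcal}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[The $K(\pi,1)$ property with adic coefficients]{The $K(\pi,1)$ property for affine varieties over finite fields: adic coefficients}
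\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a normal affine variety over a finite field which is a $K(\pi,1)$ for $\ell$-adic local systems is a rational homology manifold. Achinger's theorem for finite coefficients therefore does not extend to $\overline{\Q}_\ell$-coefficients, although we prove that it does for smooth varieties.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we decide whether affine varieties over a finite field, which by Achinger's theorem \cite{Ach} are $K(\pi,1)$ spaces for finite local systems, are also $K(\pi,1)$ spaces for $\ell$-adic local systems. The answer is negative in general. The smooth ones are, but for a normal variety this global property imposes a strong condition on every singular point.

We fix a field $k$ of characteristic $p>0$. It is finite, except in sections \ref{sec-dec} and \ref{sec-smooth} where it may also be algebraically closed. A variety is a separated $k$-scheme of finite type.

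Let $\ell\neq p$ be a prime and set $\Lambda=\overline{\Q}_\ell$. For a variety $X$ let $\Loc(X)$ be the abelian category of lisse $\Lambda$-sheaves on $X$. For each $L\in\Loc(X)$ there are natural maps
\begin{equation*}
\rho^i:\Ext^i_{\Loc(X)}(\Lambda,L)\longrightarrow H^i(X,L),
\end{equation*}
and we call $X$ an \emph{$\ell$-adic $K(\pi,1)$} if all of them are bijective. For $X$ connected and affine, Achinger's theorem identifies the target with the continuous cohomology of $\pi_1(X)$, while the source is the cohomology of its pro-algebraic completion. The question is then whether $\pi_1(X)$ is algebraically good, in the terminology of \cite{KPT}. For a normal affine variety $X$ over a finite field we prove the implications
\begin{equation*}
X\text{ is smooth}\ \Longrightarrow\ X\text{ is an $\ell$-adic }K(\pi,1)
\end{equation*}
(see \ref{th-smooth}) and
\begin{equation*}
X\text{ is an $\ell$-adic }K(\pi,1)\ \Longrightarrow\ X\text{ is a $\Lambda$-homology manifold}
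\end{equation*}
(see \ref{th-main}, which also applies to varieties that are not normal). The second is our main result. It shows for instance that the quadric cone $xy=zw$ and the cone over a smooth plane cubic are not $\ell$-adic $K(\pi,1)$'s. The failure can be seen in purely group-theoretic terms. For $p$ odd, the fundamental group of the surface
\begin{equation*}
xyz+x^4+y^4+z^4=0
\end{equation*}
has a profinite central extension by $\Z_\ell$ such that $\Z_\ell$ has finite image in every $\ell$-adic representation of the extension (\ref{th-central}).

The proof of the main result has two ingredients. The first is a constraint on the image of $\rho^i$. On a normal variety, classes of degree one obey the same lower bound on weights as on a smooth variety, and this bound passes to their compositions. The second is a supply of local systems whose cohomology sees the singularities. The constant sheaf is not enough, since a cone is acyclic. We use the Artin--Schreier sheaves of general cubic polynomials.

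The closest earlier work is \cite{Ach}. There a class modulo $\ell^n$ is killed by a covering which depends on $n$, so one cannot pass to the limit and obtain a local system of finite rank. For $\ell$-adic coefficients, Beilinson \cite{Bei} proved the corresponding statement in the limit over all dense open subsets, and smooth curves are treated in \cite[Appendix E]{AGKRRV}. Our proof for smooth varieties combines Achinger's geometric results with the method of effacement used in \cite{Bei} and \cite{Nori}. The idea that the weights on $H^1$ constrain the pro-algebraic fundamental group is familiar; see \cite{Pri} over finite fields and \cite{ADH} for normal complex varieties. The generic purity of exponential sums is due to Katz and Laumon \cite{KL}, and fourth moments are computed as in \cite{Katz} and \cite{FFK}. To our knowledge the $\ell$-adic $K(\pi,1)$ property of singular affine varieties has not been studied before.

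We do not obtain a full characterization. The converse of the second implication is left open (see \ref{rem-sharp}), and we prove that implication only over finite fields.

\section{Decomposable classes}\label{sec-dec}

\subsection{Lisse sheaves}\label{conv}
We write $D^b_c(X,\Lambda)$ for the category defined in \cite[1.1.2, 1.1.3]{WeilII} and set $H^i(X,K)=\Hom(\Lambda,K[i])$. A lisse sheaf is by definition of the form $\mc L\otimes_{\mc O}\Lambda$, where $\mc O$ is the ring of integers of a finite extension of $\Q_\ell$ and $\mc L$ is a lisse $\mc O$-sheaf. For $X$ connected, $\Loc(X)$ is thus the category of continuous finite-dimensional $\Lambda$-representations of $\pi_1(X)$. An extension of lisse sheaves is lisse, so for $A,B\in\Loc(X)$ the morphisms $A\to B[1]$ classify the extensions of $A$ by $B$ in $\Loc(X)$.

A bar denotes base change to an algebraic closure $\bar k$. If $k$ is finite and $F$ is the geometric Frobenius, there is an exact sequence \cite[5.1.2.5]{BBD}
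\begin{equation}\label{HS}
0\to H^{i-1}(\bar X,L)_F\to H^i(X,L)\to H^i(\bar X,L)^F\to 0.
\end{equation}

\begin{defn}
Let $A,B,L$ be lisse sheaves on $X$ and let $i\geq 1$.
\begin{itemize}
\item A morphism $A\to B[i]$ is \emph{decomposable} if it is a composite
$$A\to M_1[1]\to M_2[2]\to\cdots\to M_{i-1}[i-1]\to B[i]$$
with all $M_j$ lisse. Taking $A=\Lambda$, this applies to cohomology classes.
\item A class $c\in H^i(X,L)$ is \emph{effaceable} if there is a monomorphism $L\to M$ in $\Loc(X)$ which sends $c$ to zero.
\end{itemize}
\end{defn}

The map $\rho^i$ cuts a Yoneda extension into short exact sequences and composes their classes. Its image is therefore the set of decomposable classes. Decomposability is preserved by pullback along a morphism of varieties, and by composition on either side with a morphism of lisse sheaves.

\begin{lem}\label{crit}
The following conditions are equivalent.
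\begin{enumerate}
\item $X$ is an $\ell$-adic $K(\pi,1)$.
\item Every class of positive degree with lisse coefficients is decomposable.
\item Every class of positive degree with lisse coefficients is effaceable.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly (1) implies (2). A decomposable class is killed by the extension corresponding to its last factor, so (2) implies (3).

Assume (3). The maps $\rho^i$ form a morphism of $\delta$-functors in $L$, and $\rho^0$ is bijective. Suppose that $\rho^{i-1}$ is bijective for all $L$. A class in $H^i(X,L)$ killed by $L\hookrightarrow M$ is the boundary of a class in $H^{i-1}(X,M/L)$, so $\rho^i$ is surjective. Any element of $\Ext^i(\Lambda,L)$ is of the form $\delta y$ with $y\in\Ext^{i-1}(\Lambda,M/L)$ for some $L\hookrightarrow M$. If $\rho^i(\delta y)=0$, then $\rho^{i-1}(y)$ lifts to $H^{i-1}(X,M)$. Hence $y$ lifts to $\Ext^{i-1}(\Lambda,M)$ and $\delta y=0$.
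\end{proof}

\begin{rem}\label{rem-cont}
Let $X$ be connected and affine. By \cite[1.1.1]{Ach}, the map $H^*(\pi_1(X),\mc F)\to H^*(X,\mc F)$ is an isomorphism for every locally constant sheaf $\mc F$ of finite abelian groups. For $\mc F=\mc L/\ell^n$ these groups are finite, so the terms $\varprojlim^1$ vanish and $H^*(X,\mc L)$ is the continuous cohomology of $\pi_1(X)$. We use this only in \ref{th-central}.
\end{rem}

\begin{lem}\label{perm}
Let $g:Y\to X$ be a morphism of varieties.
\begin{enumerate}
\item If $g$ is finite \'etale and $X$ is an $\ell$-adic $K(\pi,1)$, then so is $Y$.
\item If $g$ is finite \'etale and surjective, and $c\in H^i(X,L)$ is such that $g^*c$ is effaceable, then $c$ is effaceable.
\item If $g$ has a section and $Y$ is an $\ell$-adic $K(\pi,1)$, then so is $X$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), a class $c\in H^i(Y,L)$ corresponds to a class $c'\in H^i(X,g_*L)$, and $c$ is the image of $g^*c'$ under $g^*g_*L\to L$. Since $g_*L$ is lisse, $c'$ is decomposable, and hence so is $c$. For (2), if $g^*L\hookrightarrow M$ kills $g^*c$, then $L\hookrightarrow g_*g^*L\hookrightarrow g_*M$ kills $c$. For (3), write $c=s^*g^*c$ where $s$ is the section.
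\end{proof}

\begin{lem}\label{tensor}
If $c\in H^i(X,L)$ is effaceable, there is a monomorphism $\Lambda\to Q$ in $\Loc(X)$ such that $L\to L\otimes Q$ kills $c$.
\end{lem}

\begin{proof}
Suppose that $L\hookrightarrow M$ kills $c$. Let $\Lambda\hookrightarrow Q$ be the pushout of $L^\vee\otimes L\hookrightarrow L^\vee\otimes M$ along the evaluation map. The composite
$$M\to L\otimes L^\vee\otimes M\to L\otimes Q$$
restricts on $L$ to the map $L\to L\otimes Q$.
\end{proof}

\section{Weights}

\subsection{Mixed sheaves}\label{facts}
Let $k$ be finite with $q$ elements and fix an isomorphism $\iota:\Lambda\to\C$. The weight of an eigenvalue $\alpha$ of $F$ is the real number $2\log_q|\iota\alpha|$, and the weights of a lisse sheaf are its pointwise $\iota$-weights. For a normal variety $Y$ we use the following facts.
\begin{enumerate}
\item Every irreducible lisse sheaf on $Y$ is pointwise $\iota$-pure. When the determinant has finite order this is the theorem of Lafforgue and Deligne (\cite[VII.7]{Laf}, \cite[1.6]{Del12}). The general case follows by twisting \cite[1.3.4]{WeilII}.
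\item For every lisse sheaf $M$ on $Y$ and every real number $a$, there is a lisse subsheaf $M'\subset M$ of weights $\leq a$ such that $M/M'$ has weights $>a$. In view of (1), this is \cite[3.4.1 (i), (ii)]{WeilII}.
\item If $M$ is lisse of weights $>a$, then $H^1(\bar Y,M)$ has weights $>a+1$.
\end{enumerate}
For $Y$ smooth, (3) is \cite[3.3.5, 3.3.10]{WeilII}. In general let $j:Y^\circ\hookrightarrow Y$ be the smooth locus. Normality gives $M=j_*j^*M$, so $H^1(\bar Y,M)$ injects into $H^1(\bar Y^\circ,M)$.

The analogue of (3) in higher degrees is false for normal varieties. It does hold for decomposable classes, in the following form.

\begin{prop}\label{prop-weights}
Let $Y$ be a normal variety and let $i\geq 1$. Let $A$ and $B$ be lisse sheaves on $Y$ of weights $\leq a$ and $>a-i$ respectively. If $u:A\to B[i]$ is decomposable, then its pullback $\bar u$ to $\bar Y$ is zero.
\end{prop}

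\begin{proof}
We argue by induction on $i$. For $i=1$ the class $\bar u\in H^1(\bar Y,A^\vee\otimes B)$ is fixed by $F$. The sheaf $A^\vee\otimes B$ has weights $>-1$, so this group has weights $>0$ by \ref{facts} (3), and $\bar u=0$.

For $i\geq 2$ write $u=v[1]\circ e$, where $M$ is lisse, $e:A\to M[1]$, and $v:M\to B[i-1]$ is decomposable. By \ref{facts} (2) there is an exact sequence of lisse sheaves
$$0\to M'\xrightarrow{\ m\ }M\to M''\to 0$$
with $M'$ of weights $\leq a-1$ and $M''$ of weights $>a-1$. By the case $i=1$, the composite $A\to M[1]\to M''[1]$ vanishes on $\bar Y$. Therefore $\bar e=\bar m[1]\circ e'$ for some morphism $e':\bar A\to\bar M'[1]$ on $\bar Y$, and
$$\bar u=(\bar v\circ\bar m)[1]\circ e'.$$
The morphism $v\circ m:M'\to B[i-1]$ is defined on $Y$ and is decomposable. Its source has weights $\leq a-1$, and $B$ has weights $>(a-1)-(i-1)$. By induction $\bar v\circ\bar m=0$.
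\end{proof}

\begin{cor}\label{cor-weights}
Let $X$ be an $\ell$-adic $K(\pi,1)$, let $L$ be a lisse sheaf on $X$ which is pure of weight $0$, and let $g:Y\to X$ be a morphism with $Y$ normal. Then
$$g^*:H^i(\bar X,L)\to H^i(\bar Y,g^*L)$$
vanishes on the sum $W$ of the generalized eigenspaces of $F$ of weights $<i$.
\end{cor}

\begin{proof}
For $i\leq 0$ we have $W=0$, so let $i\geq 1$. The space $W$ is a continuous representation of $\Gal(\bar k/k)$, and we view it as a lisse sheaf on $X$. The inclusion of $W$ is an $F$-invariant element of
$$H^i(\bar X,L)\otimes W^\vee=H^i(\bar X,L\otimes W^\vee).$$
By (\ref{HS}) it lifts to a class $c\in H^i(X,L\otimes W^\vee)$. This class is decomposable, and hence so is $g^*c$. Since $L\otimes W^\vee$ has weights $>-i$, \ref{prop-weights} shows that $g^*c$ vanishes on $\bar Y$. This is the assertion.
\end{proof}

\section{Artin--Schreier twists}

Let $k$ be finite and let $X\subset\A^N$ be a closed subscheme. Let $V$ be the affine space of polynomials of degree $\leq 3$ in $N$ variables. Fix a nontrivial character $\psi:\F_p\to\Lambda^\times$. Write $k_n$ for the extension of $k$ of degree $n$, and $\psi_n$ for the composite of $\iota\psi$ with the trace $k_n\to\F_p$. For $f\in V(k_n)$ let $L_f$ be the rank one sheaf on $X_{k_n}$ attached to $\psi$ and to the covering $t^p-t=f$. It is lisse and pure of weight $0$.

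\begin{lem}\label{generic}
Let $P$ be a perverse sheaf on $X$. There is a dense open subset $V^\circ\subset V$ such that for $f\in V^\circ(k_n)$ the following hold.
\begin{enumerate}
\item $H^m_c(\bar X,P\otimes L_f)\to H^m(\bar X,P\otimes L_f)$ is an isomorphism for all $m$.
\item These groups vanish for $m\neq 0$, and for $m=0$ their dimension does not depend on $f$ or $n$.
\item If $P$ is pure of weight $w$, then so is $H^0(\bar X,P\otimes L_f)$.
\end{enumerate}
\end{lem}

\begin{proof}
Evaluation of polynomials defines a morphism $\epsilon$ from $X$ to the dual space of $V$. It is a closed immersion because $V$ contains the coordinates. The Fourier transforms of $\epsilon_*P$ with and without compact supports coincide, and they are perverse on $V$ \cite[2.1.3, 2.1.5]{KL}. The stalk of the first at $f$ is $R\Gamma_c(\bar X,P\otimes L_f)[\dim V]$. By generic base change \cite[1.9]{Fin}, for $f$ in a dense open subset the stalk of the second is $R\Gamma(\bar X,P\otimes L_f)[\dim V]$. On a smaller dense open subset the transform is a lisse sheaf placed in degree $-\dim V$. This proves (1) and (2). In (3), the group with compact supports has weights $\leq w$ and the other has weights $\geq w$ \cite[5.1.14]{BBD}.
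\end{proof}

With linear forms in place of cubics, the group in (2) could be zero.

\begin{lem}\label{nonzero}
If $P\neq 0$, then $H^0(\bar X,P\otimes L_f)\neq 0$ for $f\in V^\circ(k_n)$.
\end{lem}

\begin{proof}
Let $t_n:X(k_n)\to\C$ be the trace function of $P$, transported by $\iota$. At a general closed point of a component of its support, $P$ has exactly one nonzero stalk cohomology group. The traces of the powers of an invertible complex matrix of positive size are nonzero infinitely often. So $t_n\neq 0$ for infinitely many $n$, and we consider only such $n$.

For $f\in V(k_n)$ set
$$S(f)=\sum_{x\in X(k_n)}t_n(x)\psi_n(f(x)),\qquad T=\sum_{x\in X(k_n)}|t_n(x)|^2>0,$$
and let $\mathbf E$ denote the average over $V(k_n)$. The evaluations at up to four distinct points of $X(k_n)$ are linearly independent forms on $V(k_n)$. Indeed, a suitable product of at most three polynomials of degree one vanishes at all of the points but a chosen one. Orthogonality of characters therefore gives $\mathbf E|S|^2=T$.

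In the same way, a quadruple $(x_1,x_2,x_3,x_4)$ contributes to $\mathbf E|S|^4$ only if the form
$$f\mapsto f(x_1)+f(x_2)-f(x_3)-f(x_4)$$
is zero. In that case no point occurs exactly once in the quadruple, so the entries are equal in pairs for at least one of the three pairings. Hence $\mathbf E|S|^4\leq 3T^2$. By the Cauchy--Schwarz inequality, the proportion of $f\in V(k_n)$ with $S(f)\neq 0$ is at least
$$(\mathbf E|S|^2)^2/\mathbf E|S|^4\geq 1/3.$$
If the dimension in \ref{generic} (2) were zero, the trace formula would give $S=0$ on $V^\circ(k_n)$. This is impossible, because the density of $V^\circ(k_n)$ in $V(k_n)$ tends to $1$.
\end{proof}

\begin{cor}\label{functor}
Let $\mc S$ be the Serre subcategory of perverse sheaves on $X$ generated by finitely many mixed perverse sheaves. There exist $n$ and $f\in V(k_n)$ such that the functor
$$\Phi(P)=H^0(\bar X,P\otimes L_f)$$
is exact on $\mc S$, kills no nonzero object of $\mc S$, and takes objects of $\mc S$ of weights $<w$ to spaces of weights $<w$. Moreover, for complexes $K\in D^b_c(X,\Lambda)$ with perverse cohomology in $\mc S$ there is a functorial isomorphism
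$$H^j(\bar X,K\otimes L_f)\simeq\Phi(\pH^jK).$$
\end{cor}

\begin{proof}
The category $\mc S$ has finitely many simple objects, and they are pure \cite[5.3.4]{BBD}. Choose $f$ in the intersection of the corresponding open sets $V^\circ$. By d\'evissage, $H^m(\bar X,P\otimes L_f)=0$ for $P\in\mc S$ and $m\neq 0$. Thus $\Phi$ is exact, and the spectral sequence of the perverse truncations of $K$ is concentrated on one line. The remaining assertions follow from \ref{generic} (3) and \ref{nonzero}.
\end{proof}

\section{Homology manifolds}

We continue to assume that $k$ is finite.

\begin{defn}
A variety $X$ is a \emph{$\Lambda$-homology manifold} if for every closed point $x$ of $\bar X$ the local cohomology $H^i_x(\bar X,\Lambda)$ has dimension one for $i=2\dim_x\bar X$ and vanishes for all other $i$.
\end{defn}

\begin{lem}\label{pure}
If the complex $\Lambda_X$ is pure of weight $0$, then $X$ is a $\Lambda$-homology manifold.
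\end{lem}

\begin{proof}
Let $Z$ be a connected component of $\bar X$. By \cite[5.3.8, 5.4.5]{BBD}, the complex $\Lambda_Z$ is a direct sum of shifted simple perverse sheaves. Its endomorphism ring is $\Lambda$, so there is only one summand. The support of a simple perverse sheaf is irreducible. Hence $Z$ is irreducible, say of dimension $d$, and $\Lambda_Z[d]$ is its intersection complex. In particular $\Lambda_Z[d]$ is self-dual, and $i_x^!\Lambda_Z\simeq\Lambda[-2d]$ for the inclusion $i_x$ of any closed point.
\end{proof}

\begin{thm}\label{th-main}
Let $X$ be an affine variety over a finite field which is an $\ell$-adic $K(\pi,1)$. Then every geometrically unibranch open subscheme $U\subset X$ is a $\Lambda$-homology manifold. In particular, if $X$ is normal, then $X$ is a $\Lambda$-homology manifold.
\end{thm}

\begin{proof}
Suppose that $U$ is not a $\Lambda$-homology manifold. Let $\nu:Y\to X$ be the normalization of $X_{\mathrm{red}}$. We reach a contradiction in three steps.
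\begin{enumerate}
\item The complex $\Lambda_X$ is mixed of weights $\leq 0$, so $\pH^j\Lambda_X$ has weights $\leq j$ for all $j$ \cite[5.4.1]{BBD}. By \ref{pure} the complex $\Lambda_U$ is not pure of weight $0$. By \cite[5.4.4]{BBD}, some $\pH^j\Lambda_U$ is then not pure of weight $j$. Fix such a $j$, and let
$$P=W_{j-1}\,\pH^j\Lambda_X$$
be the corresponding step of the weight filtration \cite[5.3.5]{BBD}. Then $P|_U\neq 0$.

\item Over $U$ the morphism $\nu$ is a universal homeomorphism, so $\Lambda_X\to\nu_*\Lambda_Y$ is an isomorphism there. The image $P'$ of $P$ in $\pH^j(\nu_*\Lambda_Y)$ is therefore nonzero.

\item Apply \ref{functor} to the Serre subcategory generated by the perverse cohomology sheaves of $\Lambda_X$ and $\nu_*\Lambda_Y$. We obtain $f\in V(k_n)$ for which
$$\nu^*:H^j(\bar X,L_f)\to H^j(\bar Y,\nu^*L_f)$$
is the result of applying $\Phi$ to $\pH^j\Lambda_X\to\pH^j(\nu_*\Lambda_Y)$. The subspace $\Phi(P)$ of the source has weights $<j$, and its image is $\Phi(P')\neq 0$. On the other hand $X_{k_n}$ is an $\ell$-adic $K(\pi,1)$ by \ref{perm} (1), and $Y_{k_n}$ is normal. This contradicts \ref{cor-weights}.\qedhere
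\end{enumerate}
\end{proof}

\begin{cor}
Let $X$ be a normal variety over a finite field and let $x$ be a closed point at which $X$ is not a $\Lambda$-homology manifold. Then no affine \'etale neighborhood of $x$ is an $\ell$-adic $K(\pi,1)$.
\end{cor}

\begin{proof}
Normality and local cohomology are unchanged by \'etale localization.
\end{proof}

\section{Smooth varieties}\label{sec-smooth}

In this section $k$ is finite or algebraically closed. In both cases $\Spec k$ is an $\ell$-adic $K(\pi,1)$, since it has no cohomology in degrees $\geq 2$. By \ref{perm} (2), in proving that a given class is effaceable we are free to replace $k$ by a finite extension.

\begin{lem}\label{fibration}
Let $g:X\to S$ be a morphism with a section $s$, where $S$ is an $\ell$-adic $K(\pi,1)$. Let $L$ be a lisse sheaf on $X$. Assume that the sheaves $R^mg_*L$ are lisse, that they vanish for $m\geq 2$, and that $g_*L\to s^*L$ is injective. Then every class $c\in H^i(X,L)$ with $i\geq 1$ is effaceable.
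\end{lem}

\begin{proof}
By \ref{tensor} there is a monomorphism $\Lambda\to Q$ in $\Loc(S)$ such that $s^*L\to s^*L\otimes Q$ kills $s^*c$. By the projection formula, $L\otimes g^*Q$ again satisfies the hypotheses. Replacing $L$ by this larger sheaf, we may assume that $s^*c=0$.

The hypotheses give a distinguished triangle
$$N[-1]\to Rg_*L\to s^*L\to N$$
with $N$ a lisse sheaf on $S$. Since $s^*c=0$, the class $c\in H^i(S,Rg_*L)$ comes from a class $c'\in H^{i-1}(S,N)$. Thus $c$ is the image of $g^*c'$ under
$$g^*N[-1]\to g^*Rg_*L\to L.$$
The cone of this composite is an extension $M$ of $g^*N$ by $L$, and $L\hookrightarrow M$ kills $c$.
\end{proof}

\begin{cor}\label{curves}
Every affine variety of dimension $\leq 1$ is an $\ell$-adic $K(\pi,1)$.
\end{cor}

\begin{proof}
We may assume that $X$ is geometrically connected and has a rational point. Then \ref{fibration} applies with $S=\Spec k$.
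\end{proof}

\subsection{Two results of Achinger}\label{Ach}
Over an algebraically closed field of characteristic $p$ the following hold.
\begin{enumerate}
\item Let $\mc F$ be a locally constant constructible $\F_\ell$-sheaf on $\A^{n+1}$, and let $g:\A^{n+1}\to\A^n$ be the projection. There is an automorphism $\varphi$ of $\A^{n+1}$ such that the sheaves $R^mg_*\varphi^*\mc F$ are locally constant and commute with base change \cite[1.3.1]{Ach}.
\item An affine variety which admits an \'etale morphism to $\A^n$ admits a finite \'etale morphism to $\A^n$ \cite[5.2.1]{Ach}.
\end{enumerate}
If $k$ is finite, both statements therefore hold after a finite extension of $k$.

\begin{thm}\label{th-smooth}
Every smooth affine variety $X$ over $k$ is an $\ell$-adic $K(\pi,1)$.
\end{thm}

\begin{proof}
We treat successively larger classes of varieties.
\begin{enumerate}
\item Let $X=\A^{n+1}$, and assume the result for $\A^n$ over all finite extensions of $k$. Let $L=\mc L\otimes_{\mc O}\Lambda$ with $\mc L$ torsion free, and let $\lambda$ be a uniformizer of $\mc O$. By \ref{Ach} (1) we may assume that the sheaves $R^mg_*(\mc L/\lambda)$ are locally constant and commute with base change. They vanish for $m\geq 2$ because the fibers of $g$ are affine lines. By d\'evissage, the sheaves $R^mg_*(\mc L/\lambda^r)$ are locally constant for all $r$ and vanish for $m\geq 2$. Hence the $R^mg_*L$ are lisse and vanish for $m\geq 2$. The fibers of $g$ are geometrically connected, so $g_*L\to s^*L$ is injective for the zero section $s$. Now apply \ref{fibration} and \ref{crit}.

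\item If $X$ is affine and \'etale over $\A^n$, the result follows from (1), \ref{Ach} (2) and \ref{perm}.

\item In general choose a closed immersion $X\subset\A^N$. Since $X$ is affine, its tangent bundle has a complement $E$ in the trivial bundle $X\times\A^N$. The total space $E$ is smooth and affine of dimension $N$, and the morphism
$$E\to\A^N,\qquad (x,v)\mapsto x+v$$
is \'etale along the zero section. Its \'etale locus $E^\circ$ is the nonvanishing locus of the Jacobian determinant, which is a section of a line bundle. So $E^\circ$ is affine, and it is an $\ell$-adic $K(\pi,1)$ by (2). The projection $E^\circ\to X$ has a section, and \ref{perm} (3) applies.\qedhere
\end{enumerate}
\end{proof}

\begin{rem}\label{rem-sharp}
By \ref{curves} a nodal affine curve is an $\ell$-adic $K(\pi,1)$, so the restriction to unibranch open sets in \ref{th-main} is necessary. Nor can the conclusion of \ref{th-main} be strengthened to smoothness. The normal singular surface $xy=z^p$ maps to $\A^2$ by a universal homeomorphism, and is therefore an $\ell$-adic $K(\pi,1)$. We do not know whether every normal affine $\Lambda$-homology manifold is an $\ell$-adic $K(\pi,1)$, even for the surface $xy=z^2$ with $p$ odd.
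\end{rem}

\section{Examples}

Let $k$ be finite. We make \ref{th-main} explicit for cones, and then give a surface for which the comparison already fails with constant coefficients.

\subsection{Cones}
Let $Z\subset\PP^N$ be smooth, geometrically connected and projectively normal, of dimension $n\geq 1$, and let $X$ be the affine cone over $Z$. The blow-up of the vertex is a line bundle over $Z$ and has the same cohomology as its zero section. It follows that $\bar X$ has the cohomology of a point, so that $H^{i+1}_0(\bar X,\Lambda)=H^i(\bar X-\{0\},\Lambda)$ for $i\geq 1$.

If $X$ is an $\ell$-adic $K(\pi,1)$, these groups vanish for $1\leq i\leq 2n$ by \ref{th-main}. The Gysin sequence of the $\G_m$-torsor $X-\{0\}\to Z$ then shows that $H^*(\bar Z,\Lambda)$ is generated by the hyperplane class. This excludes all curves of positive genus, and all Segre varieties $\PP^a\times\PP^b$ with $a,b\geq 1$. The case $a=b=1$ is the quadric $xy=zw$.

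\subsection{A quartic surface}\label{quartic}
Let $h(x,y,z)$ be a quartic form over $k$ defining a smooth curve $C\subset\PP^2$ which meets the triangle $\Delta=\{xyz=0\}$ transversally and away from its vertices. For $p$ odd one can take $h=x^4+y^4+z^4$. Let $X\subset\A^3$ be the surface
$$xyz+h(x,y,z)=0.$$
Its blow-up $Y$ at the origin is given by $xyz+t\,h=0$ in the total space of $\mc O_{\PP^2}(-1)$, where $t$ is the fiber coordinate. Thus $Y$ is the complement of the strict transform of $C$ in the blow-up of $\PP^2$ along $C\cap\Delta$. In particular $Y$ is smooth and irreducible. So $X$ is an irreducible hypersurface with an isolated singularity, and hence it is normal.

The Gysin sequence gives $H^1(\bar Y,\Q_\ell)=0$, because $\bar Y$ is the complement of one smooth irreducible curve in a smooth projective rational surface. The fiber of $Y\to X$ over the origin is $\Delta$, and $H^1(\bar\Delta,\Q_\ell)=\Q_\ell$ with trivial action of $F$. The exact sequence
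$$H^1(\bar Y,\Q_\ell)\to H^1(\bar\Delta,\Q_\ell)\to H^2(\bar X,\Q_\ell)$$
now shows that $H^2(\bar X,\Q_\ell)^F\neq 0$. By (\ref{HS}) there is a class $c\in H^2(X,\Z_\ell)$ with nonzero image in $H^2(\bar X,\Lambda)$. Its image $c_\Lambda\in H^2(X,\Lambda)$ is not decomposable, by \ref{prop-weights} with $A=B=\Lambda$ and $a=0$. An effaceable class of degree two is the boundary of a class of degree one, so $c_\Lambda$ is not effaceable either.

By \ref{rem-cont}, the class $c$ defines a central extension of profinite groups
$$0\to\Z_\ell\to\Gamma\to\pi_1(X)\to 1.$$
The next statement is analogous to Deligne's theorem on central extensions of arithmetic groups \cite{Del78}, with $\ell$-adic representations in place of finite quotients.

\begin{thm}\label{th-central}
The subgroup $\Z_\ell\subset\Gamma$ has finite image under every continuous representation $r:\Gamma\to\GL_n(\Lambda)$.
\end{thm}

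\begin{proof}
Let $\gamma$ be a topological generator of $\Z_\ell$. We must show that $r(\gamma)$ has finite order. Since $\gamma$ is central, its generalized eigenspaces are subrepresentations, and we may assume that it has a single eigenvalue $\alpha$. As $\Gamma$ is compact, $r$ is defined over a finite extension of $\Q_\ell$ and $\det r$ takes values in the units.

If $\alpha$ were not a root of unity, then $\log\det r:\Gamma\to\Lambda$ would be a continuous homomorphism which is nonzero on $\Z_\ell$. This would give $c_\Lambda=0$. So $\alpha$ is a root of unity, and it remains to see that the unipotent part of $r(\gamma)$ is trivial.

Suppose that it is not. Let $G$ be the Zariski closure of $r(\Gamma)$. The Zariski closure of $r(\Z_\ell)$ is a central subgroup $\mu\times\G_a$ with $\mu$ finite. We obtain a central extension of affine algebraic groups
$$0\to\G_a\to G/\mu\to H\to 1.$$
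The representation $r$ maps the extension $\Gamma$ to this one, and the induced map $\Z_\ell\to\G_a(\Lambda)$ is multiplication by a nonzero scalar. A $\G_a$-torsor over an affine variety is trivial, so the algebraic extension is given by a regular $2$-cocycle. Let $b\in H^2(H,\Lambda)$ be its class. The pullback of $b$ along $\pi_1(X)\to H(\Lambda)$ is a nonzero multiple of $c_\Lambda$.

The regular representation $\mc O(H)$ has no higher cohomology, and it is the union of its finite-dimensional subrepresentations. Hence $b$ dies in $H^2(H,Q)$ for some finite-dimensional subrepresentation $Q$ containing the constants. Viewing $Q$ as a lisse sheaf on $X$, we find that $c_\Lambda$ is effaceable, contrary to \ref{quartic}.
\end{proof}

\end{document}
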